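\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Failure of generic uniqueness]{Failure of generic uniqueness for the anisotropic Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Morgan and of Caldini, Marchese, Merlo and Steinbr\"uchel, the Plateau problem has a unique solution for a generic boundary in two cases: for elliptic integrands in codimension one, and for the area in any codimension. We show that generic uniqueness is false for elliptic integrands in high codimension. In every dimension $m\geq2$ we construct a smooth, even, uniformly convex integrand with constant coefficients, and a $C^1$-open set of connected boundaries, each of which spans an infinite-dimensional family of minimizers. The same holds for the Dirichlet problem of a strongly polyconvex functional. The minimizers solve a first order elliptic system which admits all nearby Dirichlet data, because the tangent planes oscillate at the boundary along the geodesic flow of a closed hyperbolic surface.
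\end{abstract}

\maketitle

\section{Introduction}

A continuous function on a compact subset of $\R^n$ may have many minimum points, but after adding almost any linear function it has only one. In the Plateau problem one expects a perturbation of the boundary to have the same effect. Morgan proved this for the area in $\R^3$ \cite{M78}, and then for hypersurfaces minimizing an elliptic integrand with constant coefficients \cite{M81}. For the area it is now known in all dimensions and codimensions \cite{M82,CMMS}. To our knowledge the remaining case, that of elliptic integrands in higher codimension, was open. We answer it in the negative, within the class of uniformly convex integrands with constant coefficients (see \S\ref{s:int} for the definitions). We denote by $\T^k$ the $k$-dimensional torus and by $\D$ the open unit disc.

\begin{theorem}\label{t:main}
For every $m\geq2$ there exist an integer $N$, a smooth, uniformly convex integrand $F$ of degree $m$ on $\R^{m+N}$, a smooth embedding $g_0:\T^{m-1}\to\R^{m+N}$ and $\delta>0$ with the following property. If $\|g-g_0\|_{C^1}<\delta$, then $g$ is an embedding, and $g(\T^{m-1})$ bounds a family of pairwise distinct $F$-minimizing integral currents, parametrized continuously by a ball of an infinite-dimensional Banach space.

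Each of these currents is the graph, with multiplicity one, of a Lipschitz map which is smooth in the interior of its domain. The domain is diffeomorphic to $\D\times\T^{m-2}$.
\end{theorem}

Thus neither uniqueness nor finiteness of the set of minimizers is generic. This applies to Baire category in any class $C^{k,\alpha}$ with $k\geq1$, and to any measure on boundaries which is positive on open sets. For $m=2$ the boundaries are all the curves $C^1$-close to $\{(z,z^2,0):|z|=1\}$, and the minimizers are embedded discs. In Theorem \ref{t:poly} we obtain the corresponding statement for polyconvex functionals.

\subsection{Outline of the proof of Theorem \ref{t:main}}
We look for a submanifold $K\subset\R^{N\times m}$ of codimension $N$ and an integrand $F$ for which the form $dx^1\wedge\dots\wedge dx^m$ calibrates the graph of every solution of
\begin{equation}\label{e:incl}
Du\in K.
\end{equation}
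Proposition \ref{p:F} gives two conditions on $K$ which guarantee that $F$ exists. They make \eqref{e:incl} a first order elliptic system. For such a system one can normally prescribe only half of the Dirichlet data, as for the Cauchy--Riemann equations.

This count changes if the coefficients oscillate near the boundary. Let $M$ be a matrix function on $\D$ whose columns are holomorphic, with $|M|\leq C(1-|z|)^{-4}$ and $|M^{-1}|\leq C(1-|z|)^4$. Such a matrix exists if it is only required to be real linear. The system $\bar\partial(Mv)=0$ is elliptic and has no terms of order zero. It has Lipschitz solutions with arbitrary smooth boundary values, because $\bar\partial$ is surjective on functions of polynomial growth. Moreover, $M^{-1}f$ is a solution vanishing on $\partial\D$ for every holomorphic polynomial $f$.

We have to produce such coefficients by linearizing the autonomous system \eqref{e:incl}. In Proposition \ref{p:model} we construct a map $u_0$ with smooth boundary values, whose gradient determines a point of the unit tangent bundle of a closed hyperbolic surface. Any smooth function of that point can then be used as a coefficient. In Proposition \ref{p:lin} we add many copies of the system above and use their solutions as controls, so that the whole linearized operator becomes surjective. The implicit function theorem concludes the proof.

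\subsection{Comparison with earlier results}
For the history of the question we refer to \cite{CMMS}, where it is traced to \cite[I.11]{Alm}. The proofs in \cite{M78,M81,M82,CMMS} combine boundary regularity with unique continuation. In \cite{CMMS} the boundary regularity is provided by \cite{DDHM}. With the same tools, Dimler and Lee \cite{DL} show that, for the area, a smoothly calibrated current with connected smooth boundary is the only minimizer. Our currents are calibrated by a constant form, so that theorem does not extend to elliptic integrands either.

Morgan \cite{M76} found a symmetric curve in $\R^4$ which bounds a continuum of area minimizing surfaces. Spadaro \cite{Sp}, answering a question of Ball, found a boundary datum with two minimizers for a strictly polyconvex functional. These examples concern special data, whereas ours persist under every small perturbation of the datum.

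The strategy of choosing the gradients first and the integrand afterwards comes from the theory of singular minimizers, see \cite{SY,MS}; a singular minimizer of a strongly polyconvex functional in the plane was found recently by Guerra and Tione \cite{GT}. Our convex extension follows the approach of Ghomi \cite{Gh}. The notion of taming is modelled on Gromov's \cite{Gr}, and the use of minors to force a measure to be a Dirac mass is as in \cite{Sv}. The loss of coercivity of elliptic systems with discontinuous coefficients is also classical, see \cite{LD}.

\section{Notation and Preliminaries}

\subsection{Integrands and currents}\label{s:int}
A \emph{smooth, uniformly convex integrand} of degree $m$ on $\R^{m+N}$ is a norm $F$ on $\Lambda_m(\R^{m+N})$ whose unit sphere is a $C^\infty$ hypersurface with positive principal curvatures. Then $F-c|\cdot|$ is convex for some $c>0$, so $F$ is elliptic in the sense of Almgren \cite[5.1.2]{Fed}. For a compactly supported integral $m$-current $T$ we set $F(T)=\int F(\vec T)\,d\|T\|$. We call $T$ \emph{$F$-minimizing} if $F(T)\leq F(S)$ for every such current $S$ with $\partial S=\partial T$.

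We write $\varphi=dx^1\wedge\dots\wedge dx^m$. For $\xi\in\R^{N\times m}$ with columns $\xi_1,\dots,\xi_m$ we set
\[
\tau(\xi)=(\mathbf e_1,\xi_1)\wedge\dots\wedge(\mathbf e_m,\xi_m).
\]
Up to signs, the coordinates of $\tau(\xi)$ are $1$ and the minors of $\xi$. Every simple $m$-vector $\zeta$ with $\varphi(\zeta)\neq0$ equals $\varphi(\zeta)\tau(\xi)$ for a unique $\xi$.

\subsection{Null forms and symbols}
A \emph{null form} on $\R^{N\times m}$ is a linear combination of the $2\times2$ minors. Equivalently, it is a sum of terms $\langle\xi_i,B\xi_j\rangle$ with $B$ antisymmetric. This class is preserved when $\xi$ is multiplied on either side by a fixed matrix. A compactly supported probability measure $\nu$ on $\R^{N\times m}$ is \emph{balanced} if
\[
\iint\omega(A-B)\,d\nu(A)\,d\nu(B)=0\qquad\text{for every null form }\omega,
\]
that is, if $\int\omega\,d\nu=\omega(\int A\,d\nu(A))$ for every null form.

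A \emph{symbol} on $\R^N$ is a linear map $\sigma:\R^{N\times m}\to\R^N$. A null form \emph{tames} $\sigma$ if it is positive definite on $\ker\sigma$. In that case $\ker\sigma$ contains no matrix of rank one, so $\sigma$ is surjective and the operator $u\mapsto\sigma(Du)$ is elliptic.

We fix real symmetric $d\times d$ matrices $\gamma_1,\dots,\gamma_{m+1}$ with $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}\Id$. The Dirac symbol $\gamma(\xi)=\sum_{i=1}^m\gamma_i\xi_i$ on $\R^d$ is tamed by the null form
\[
\omega_D(\xi)=|\xi|^2-|\gamma(\xi)|^2 .
\]
We use the same notation on direct sums of copies of $\R^d$.

The following elementary fact will be used often, mostly for quadratic forms restricted to a sphere.
\begin{itemize}
\item[($*$)] If $q_0,q_1$ are continuous on a compact space, $q_1\geq0$, and $q_0>0$ on $\{q_1=0\}$, then $q_0+\lambda q_1>0$ for all large $\lambda$.
\end{itemize}

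\subsection{The domain and the state space}
Let $\Omega=\D\times\T^{m-2}$, where $\T^{m-2}=\R^{m-2}/\mathbb Z^{m-2}$, so that $\partial\Omega\simeq\T^{m-1}$. We write $x=(z,y)$ with $z=x_1+ix_2$, and we regard functions on $\Omega$ as periodic in $y$. For $m=2$ there is no variable $y$. Since $\T^{m-2}$ embeds in $\R^{m-1}$, we can fix an orientation preserving embedding $\iota:2\D\times\T^{m-2}\to\R^m$, with $\iota(z)=z$ if $m=2$.

Let $\rho=(1-|z|^2)/2$, so that $|dz|/\rho$ is the hyperbolic metric. Fix a closed oriented hyperbolic surface $\Sigma$, with universal covering $\pi:\D\to\Sigma$ and unit tangent bundle $E$. On $E$ we have the vertical field $V$, the geodesic field $H_1$, and $H_2=[V,H_1]$. In the local coordinates $(z,\theta)$ of the unit vector $\rho e^{i\theta}$ at $z$,
\[
V=\partial_\theta,\qquad H_1=\cos\theta\,(\rho\partial_1+x_2\partial_\theta)+\sin\theta\,(\rho\partial_2-x_1\partial_\theta),
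\]
and one computes
\begin{equation}\label{e:comm}
[V,H_1]=H_2,\qquad[V,H_2]=-H_1,\qquad[H_1,H_2]=-V.
\end{equation}
Let $e(z)=d\pi_z(\rho\partial_1)\in E$, which corresponds to $\theta=0$. For $Y\in C^\infty(E;\R^n)$ we have
\begin{equation}\label{e:chain}
\rho\partial_1(Y\circ e)=(H_1Y-x_2VY)\circ e,\qquad\rho\partial_2(Y\circ e)=(H_2Y+x_1VY)\circ e.
\end{equation}
Treating $z\in\mathbb C$ as a parameter, we define $\cG_zY:E\to\R^{n\times2}$ by
\[
\cG_zY=\big(H_1Y-x_2VY-x_1Y,\;H_2Y+x_1VY-x_2Y\big).
\]
Since $\partial_i\rho=-x_i$, on $\D$ we have
\begin{equation}\label{e:grad}
D(\rho\,Y\circ e)(z)=\cG_zY(e(z)).
\end{equation}
Finally we set
\[
X=E\times2\D\times\T^{m-2},\qquad s(x)=(e(z),x),\qquad X_0=s(\Omega)\cup(E\times\partial\Omega).
\]
The set $X_0$ is compact.

\subsection{Weighted H\"older spaces}
Let $\cC^j_k$ be the Banach space of vector valued functions on $\Omega$ with finite norm
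\[
\|f\|_{j,k}=\sup_{x\in\Omega}\rho(x)^k\,\|f(x+\rho(x)\,\cdot\,)\|_{C^{j,1/2}(B_{1/2})}.
\]
Differentiation maps $\cC^{j+1}_k$ to $\cC^j_{k+1}$, and $\cC^j_k\cdot\cC^j_l\subset\cC^j_{k+l}$. The elements of $\cC^1_{-1}$ are Lipschitz and vanish on $\partial\Omega$. By \eqref{e:chain}, if $f$ is smooth near $X_0$, then $f\circ s\in\cC^j_0$ for every $j$. By interpolation, for $0<\delta\leq1$,
\begin{equation}\label{e:interp}
|f|\leq\delta\ \text{ and }\ \rho|Df|\leq1\qquad\Longrightarrow\qquad\|f\|_{0,0}\leq C\delta^{1/2}.
\end{equation}
Let $\eta$ be a mollifier supported in $B_1$. For $\delta\leq1/4$ set $S_\delta f(x)=\int f(x+\delta\rho(x)t)\eta(t)\,dt$. Then $S_\delta:L^\infty\to\cC^j_0$ is bounded for every $j$, and \eqref{e:interp} gives
\begin{equation}\label{e:moll}
\|S_\delta f-f\|_{0,0}\leq C\delta^{1/2}\|f\|_{1,0}.
\end{equation}
Let $\cE$ be a bounded linear extension operator $C^1(\partial\Omega)\to C^1(\overline\Omega)$, followed by $S_{1/4}$. Differentiating under the integral, we see that $\cE g$ is a $C^1$ extension of $g$, smooth in $\Omega$, with
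\begin{equation}\label{e:ext}
\|\cE g\|_{C^1(\overline\Omega)}+\|D\cE g\|_{0,0}\leq C\|g\|_{C^1(\partial\Omega)}.
\end{equation}
We use freely the interior Schauder estimates for first order elliptic systems \cite{DN}: if the coefficients and the right-hand side are of class $C^{j,1/2}$, then the solutions are of class $C^{j+1,1/2}$, with the usual local bounds.

\section{Proof of Theorem \ref{t:main}: The integrand}

The purpose of this section is to prove the following criterion.

\begin{proposition}\label{p:F}
Let $K\subset\R^{N\times m}$ be a smooth embedded submanifold, not necessarily closed, and let $Z\subset K$ be compact. Assume that:
\begin{itemize}
\item[(a)] for every $A\in Z$ there is a null form which is positive definite on $T_AK$ and positive at $B-A$ for every $B\in Z\setminus\{A\}$;
\item[(b)] every balanced measure on $Z$ is a Dirac mass.
\end{itemize}
Then there is a smooth, uniformly convex integrand $F$ such that $F\geq\varphi$ on simple $m$-vectors, and $F(\tau(A))=1$ for all $A$ in a neighbourhood of $Z$ in $K$.
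\end{proposition}

\subsection{Proof of Proposition \ref{p:F}: Balanced measures}
We first show that the assumptions pass to a neighbourhood of $Z$.

\begin{lemma}\label{l:gap}
Assume only \textup{(a)}. There are a compact neighbourhood $Z'$ of $Z$ in $K$, a constant $c>0$ and null forms $\omega_A$, depending smoothly on $A\in\R^{N\times m}$, such that
\begin{equation}\label{e:tame}
\omega_A(B-A)\geq c|B-A|^2\qquad\text{for all }A,B\in Z'.
\end{equation}
The balanced measures on $Z'$ which are not Dirac masses form a weakly$^*$ compact set.
\end{lemma}

\begin{proof}
Let $A_0\in Z$ and let $\omega$ be given by (a). The secant directions of $K$ near $A_0$ are close to $T_{A_0}K$. Hence $\omega(B-A)\geq c|B-A|^2$ for $A,B$ in an open neighbourhood $O$ of $A_0$ in $K$. On the compact set $Z\setminus O$ the function $\omega(\cdot-A_0)$ has a positive lower bound. So the inequality holds, with a smaller $c$, for all $A\in K$ near $A_0$ and all $B\in K$ near $Z$. A finite partition of unity in the variable $A$ gives \eqref{e:tame}.

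The set of balanced measures on $Z'$ is weakly$^*$ compact. It remains to show that a balanced measure $\nu$ close to a Dirac mass $\delta_A$ is itself a Dirac mass. Choose $r>0$ so small that
\[
\omega_A(B-B')\geq\tfrac c2|B-B'|^2\qquad\text{for }B,B'\in Z'\text{ with }|B-A|<2r.
\]
This is possible by \eqref{e:tame} at $B$. Suppose that $\nu(B_r(A))>1-\eps\geq\frac12$, and let $t=\nu(Z'\setminus B_{2r}(A))<\eps$. The integrand below can be negative only if both points lie outside $B_{2r}(A)$. Therefore
\[
0=\iint\omega_A(B-B')\,d\nu\,d\nu\geq\tfrac c4r^2t-Ct^2 .
\]
If $\eps$ is small, this forces $t=0$. But then $\iint|B-B'|^2\,d\nu\,d\nu=0$.
\end{proof}

By the lemma and (b), there is a compact neighbourhood $Z_1$ of $Z$ in $K$, contained in the interior of $Z'$, on which all balanced measures are Dirac masses. Indeed, otherwise we could shrink the neighbourhood to $Z$ and pass to the limit. After multiplying $\omega_A$ by a constant, we assume $\omega_A(B-A)\leq1$ for $A,B\in Z'$.

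\subsection{Proof of Proposition \ref{p:F}: Convex extension}
Let $\ell_A$ be the linear functional on $\Lambda_m(\R^{m+N})$ defined by
\[
\ell_A(\tau(\xi))=1-\omega_A(\xi-A).
\]
For $\zeta$ near $\tau(Z_1)$, let $\tau(A(\zeta))$ be the nearest point of $\tau(K)$, and set
\[
f(\zeta)=\ell_{A(\zeta)}(\zeta)+\mu\,|\zeta-\tau(A(\zeta))|^2,
\]
where $\mu$ is a large constant. Then $f=1$ on $\tau(K)$, and $df_{\tau(A)}=\ell_A$. Indeed, the two functionals agree on normal vectors, and both vanish on tangent vectors. If $A(t)$ is a curve in $K$, differentiating $f(\tau(A(t)))=1$ twice gives
\[
D^2f\big(d\tau(\dot A),d\tau(\dot A)\big)=2\omega_A(\dot A)\geq2c|\dot A|^2.
\]
By ($*$), $D^2f$ is positive definite at the points of $\tau(Z_1)$ when $\mu$ is large.

The function $f\circ\tau$ equals $1$ on $K$, and its differential vanishes there. Since $\tau$ is an immersion, its Hessian is positive in the directions normal to $K$ when $\mu$ is large. We fix such a $\mu$, so that $f\circ\tau\geq1$ near $Z_1$. Moreover $\partial_tf(t\tau(\xi))$ is close to $\ell_A(\tau(A))=1$ when $(t,\xi)$ is near $\{1\}\times Z_1$. We extend $f$ as an even function to a neighbourhood of $P=\tau(Z_1)\cup(-\tau(Z_1))$, and we conclude that
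\begin{equation}\label{e:near}
f(\zeta)>1\qquad\text{for every simple $\zeta$ near $P$ with }\varphi(\zeta)>1.
\end{equation}

For distinct $a,b\in P$ we have $f(b)-f(a)-df_a(b-a)=1-df_a(b)>0$, because this number is of the form $\omega_A(B-A)$ with $B\neq A$, or $2-\omega_A(B-A)$. Since also $D^2f>0$ on $P$, there are a compact symmetric neighbourhood $P'$ of $P$ and $c'>0$ such that
\[
f(b)\geq f(a)+df_a(b-a)+c'|b-a|^2\qquad\text{for }a,b\in P'.
\]
For arbitrary $b$, let $f_1(b)$ be the maximum of the right-hand side over $a\in P'$. Then $f_1$ is even, $f_1=f$ on $P'$, and $f_1-c'|\cdot|^2$ is convex. Let $\chi$ be an even cutoff, supported in the interior of $P'$ and equal to $1$ near $P$. Let $f_2=\chi f+(1-\chi)\tilde f_1$, where $\tilde f_1$ is an even mollification of $f_1$. As the radius of mollification tends to zero, $\tilde f_1\to f$ in $C^2$ on the support of $\chi$. So we can arrange that $D^2f_2\geq c'\,\Id$ everywhere.

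Let $O$ be an open neighbourhood of $P$ on which $f_2=f$ and \eqref{e:near} holds. Consider the compact set
\[
Q=\{\zeta\text{ simple}:\ \varphi(\zeta)\geq1,\ f_2(\zeta)\leq1\}\setminus O.
\]
It does not meet $\conv P$. Indeed, a point of $Q\cap\conv P$ would have the form $\tau(\xi)=\int\tau\,d\nu$, with $\nu$ a probability measure on $Z_1$. Then $\nu$ would be balanced, hence a Dirac mass, and the point would lie in $P\subset O$.

Now add to $f_2$ a large multiple of an even mollification of $(\dist(\cdot,\conv P)-\eps)_+$, where $\eps$ is small and the radius of mollification is less than $\eps$. We obtain a smooth even function $\Phi$ such that
\begin{equation}\label{e:Phi}
\begin{gathered}
D^2\Phi\geq c'\,\Id,\qquad\Phi=1\text{ on }\tau(Z_1),\\
\Phi(\zeta)>1\quad\text{for every simple $\zeta$ with }\varphi(\zeta)>1.
\end{gathered}
\end{equation}
By evenness and strict convexity $\Phi(0)<1$. The norm $F$ with unit ball $\{\Phi\leq1\}$ has the required properties.\qed

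\section{Proof of Theorem \ref{t:main}: The model surface}

We now construct the map $u_0$ around which we will linearize.

\begin{proposition}\label{p:model}
There exist a multiple $N_0$ of $d$, a map $u_0\in C(\overline\Omega;\R^{N_0})$ with smooth restrictions to $\Omega$ and to $\partial\Omega$, a smooth map $G:X\to\R^{N_0\times m}$, and symbols $\sigma^0_s$ on $\R^{N_0}$, smooth in $s$ near $X_0$, such that:
\begin{itemize}
\item[(i)] $Du_0\,(D\iota)^{-1}=G\circ s$ in $\Omega$, and $G$ embeds a neighbourhood of $X_0$;
\item[(ii)] $\sigma_s^0\circ dG_s=0$ for every $s\in X_0$;
\item[(iii)] for every $s\in X_0$, some null form tames $\sigma^0_s$ and is positive at $G(s')-G(s)$ for every $s'\in X_0\setminus\{s\}$;
\item[(iv)] every balanced measure on $G(X_0)$ is a Dirac mass.
\end{itemize}
\end{proposition}

\subsection{Proof of Proposition \ref{p:model}: Taming}
We begin with the oscillating components of $u_0$, which depend only on $z$.

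\begin{lemma}\label{l:Y}
There are $Y\in C^\infty(E;\R^n)$, $c>0$, and null forms $\alpha_{e,z}$ on $\R^{n\times2}$, depending smoothly on $e\in E$ and on $z$ near $\overline\D$, such that
\begin{equation}\label{e:Y}
\alpha_{e,z}\big(\cG_zY(e')-\cG_zY(e)\big)\geq c\,\dist(e,e')^2\qquad\text{for all }e'\in E.
\end{equation}
\end{lemma}

\begin{proof}
As in the proof of Lemma \ref{l:gap}, if \eqref{e:Y} holds at one point $(e,z)$, then it holds nearby with the same form and a smaller constant. It is also preserved when components are appended to $Y$. By compactness and a partition of unity, it suffices to find $Y$ and $\alpha$ for a fixed $(e,z)\in E\times\overline\D$.

Choose a holomorphic coordinate $\zeta$, $|\zeta|<2r_0$, on $\Sigma$, centred at the base point of $e$ and such that $e=\partial/\partial\zeta_1$. The unit vectors over $\zeta$ are $e'=\lambda(\zeta)e^{i\theta}$, with $\lambda$ smooth and $\lambda(0)=1$. For $\Psi:\Sigma\to\R^2$, regarded as a function on $E$, we have
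\[
\cG_z\Psi(e')=\lambda(\zeta)D\Psi(\zeta)R_\theta-\Psi(\zeta)\otimes z,
\]
where $R_\theta$ is the rotation by $\theta$. Let $\chi$ be a cutoff with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Let $\kappa$ be smooth and nondecreasing, equal to $t^2$ on $[0,1]$ and constant on $[2,\infty)$. For small $r<r_0/4$ define
\[
\Psi_1=\chi\Big(\frac{|\zeta|}r\Big)\zeta,\qquad
\Psi_2=r\,\kappa\Big(\frac{|\zeta|}r\Big)\chi\Big(\frac{|\zeta|}{r_0}\Big)\frac{\zeta^2}{|\zeta|^2},
\]
both extended by zero. Then $\cG_z\Psi_1(e)=\Id$ and $\cG_z\Psi_2(e)=0$. Put $\Delta_i(e')=\det(\cG_z\Psi_i(e')-\cG_z\Psi_i(e))$. The constants below do not depend on $r$.

For $|\zeta|\leq r$ we have $\cG_z\Psi_1(e')=R_\theta+O(|\zeta|/r)$ and $\Psi_2=\zeta^2/r$. Since $R_\theta-\Id$ is a conformal matrix with determinant $|e^{i\theta}-1|^2$, for small $r$ we get
\[
\Delta_1\geq\tfrac12|e^{i\theta}-1|^2-C_0\frac{|\zeta|^2}{r^2},\qquad
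\Delta_2\geq\big(4\lambda^2-C|\zeta|\big)\frac{|\zeta|^2}{r^2}\geq\frac{|\zeta|^2}{r^2}.
\]
Over the rest of $\Sigma$ we have $\Delta_1=1$, $|\Psi_2|\leq Cr$ and $|D\Psi_2|\leq C$. Moreover $\det D\Psi_2\geq0$ for $|\zeta|\leq r_0/2$, because $\kappa$ is nondecreasing, and $|D\Psi_2|\leq Cr$ for $|\zeta|\geq r_0/2$. Hence $\Delta_2\geq-Cr$ there. For small $r$ we conclude that $\Delta_1+(C_0+1)\Delta_2\geq c\dist(e,\cdot)^2$ on $E$, and we take $Y=(\Psi_1,\Psi_2)$.
\end{proof}

We show in three steps that any $Y$ as in Lemma \ref{l:Y} leads to (i)--(iii).

\emph{Step 1: a symbol in two variables.} By \eqref{e:Y}, $\cG_zY$ is an embedding of $E$, and $\alpha=\alpha_{e,z}$ is positive definite on the three-dimensional space $\Pi=d(\cG_zY)(T_eE)$. Regard $\R^n$ as $\R^n\times\{0\}\subset\R^{2n}$, and $\alpha$ as an alternating form evaluated on the two columns of a matrix. The form $\tilde\alpha=\alpha+\sum_{a=1}^ndu^a\wedge du^{n+a}$ is nondegenerate on $\R^{2n}$. As a quadratic form on $\R^{2n\times2}$ it therefore has signature $(2n,2n)$, and it agrees with $\alpha$ on $\R^{n\times2}$.

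Add to $\Pi$ the positive spectral subspace of the restriction of $\tilde\alpha$ to the $\tilde\alpha$-orthogonal complement of $\Pi$. We obtain a $2n$-dimensional space, smooth in $(e,z)$, on which $\tilde\alpha$ is positive definite. It meets $\{\xi_1=0\}$ trivially, so it equals $\{\xi_2=\mathsf A\xi_1\}$ for a smooth matrix $\mathsf A=\mathsf A_{e,z}$. Since $\mathsf A^T$ is conjugate to $\mathsf A$, at each $(e,z)$ some null form is positive definite on $\{\xi_2=\mathsf A^T\xi_1\}$ as well.

\emph{Step 2: a symbol in $m$ variables.} On $\R^{4n}$ consider the symmetric matrices
\[
\mathsf S_1=-\begin{pmatrix}0&\mathsf A^T\\ \mathsf A&0\end{pmatrix},\qquad
\mathsf S_2=\begin{pmatrix}0&\Id\\ \Id&0\end{pmatrix}.
\]
Let $\psi$ be the first basis vector of $\R^d$, and regard $\R^n$ as the subspace $(\R^n\times\{0\})\otimes\psi$ of $\R^{4n}\otimes\R^d$. On the latter space define
\begin{align*}
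\mathsf S(\xi)&=(\mathsf S_1\otimes\Id)\xi_1+(\mathsf S_2\otimes\Id)\xi_2,\\
\hat\sigma_{e,z}(\xi)&=(\Id\otimes\gamma_1)\mathsf S(\xi)+\sum_{j=3}^m(\Id\otimes\gamma_j)\xi_j.
\end{align*}
The kernel of $\hat\sigma_{e,z}$ contains $\Pi$, where matrices with two columns are completed by zeros. The matrices $\mathsf S_i\otimes\gamma_1\gamma_j$ for $j\geq3$, and $\Id\otimes\gamma_j\gamma_k$ for $j\neq k$, are antisymmetric. Hence
\[
|\hat\sigma_{e,z}(\xi)|^2=|\mathsf S(\xi)|^2+\sum_{j\geq3}|\xi_j|^2+\beta(\xi),
\]
where $\beta$ is a null form which vanishes if $\xi_3=\dots=\xi_m=0$. Taking the direct sum of the forms of Step 1, we find a null form $\alpha'$ in the first two columns which tames $\mathsf S$, as a symbol in two variables, and restricts to $\alpha$ on $\R^{n\times2}$. On $\ker\hat\sigma_{e,z}$ we have
\[
\hat\omega:=\alpha'-\lambda\beta=\alpha'+\lambda\Big(|\mathsf S(\xi)|^2+\sum_{j\geq3}|\xi_j|^2\Big).
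\]
By ($*$), $\hat\omega$ tames $\hat\sigma_{e,z}$ for large $\lambda$. It still restricts to $\alpha$ on $\R^{n\times2}$.

\emph{Step 3: recording the position.} Define $q=(q^2,\dots,q^m):\R^m\to\R^{(m-1)d}$ by $q^j(p)=(p_1+p_j\gamma_1\gamma_j)^2\psi$. The map $p\mapsto Dq(p)$ is linear and injective, and $\gamma(Dq)=0$ because $\gamma_1+\gamma_j\gamma_1\gamma_j=0$. Set $N_0=(m-1)d+4nd$ and
\begin{gather*}
u_0=(q\circ\iota,\;\rho\,Y\circ e),\\
G(e,x)=\big(G'(x),G''(e,x)\big)=\big(Dq(\iota(x)),\;\cG_zY(e)\,D\iota(x)^{-1}\big).
\end{gather*}
The map $G$ is an injective immersion on $E\times\overline\Omega$, so (i) follows from \eqref{e:grad}.

For $s=(e,x)$ define
\[
\sigma^0_s(\xi',\xi'')=\big(\gamma(\xi'),\;\hat\sigma_{e,z}(\xi''D\iota(x))-C_s\xi'\big).
\]
Here $C_s$ is the linear map which sends $\partial_{x_i}G'$ to $\hat\sigma_{e,z}((\partial_{x_i}G'')D\iota)$ for $i=1,\dots,m$, and vanishes on the orthogonal complement of these $m$ independent matrices. It is smooth in $s$. The symbol $\sigma_s^0$ annihilates the derivatives of $G$ in $x$ by the choice of $C_s$, and those in $e$ by Step 2. This proves (ii).

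Fix $s\in X_0$ and let $\omega(\xi',\xi'')=\hat\omega(\xi''D\iota(x))+\lambda\omega_D(\xi')$. By ($*$), $\omega$ tames $\sigma^0_s$ for some $\lambda$. By (i) and (ii), $\omega(G(s')-G(s))>0$ for all $s'\neq s$ in an open neighbourhood $O$ of $s$. Both properties persist when $\lambda$ increases, since
\begin{equation}\label{e:pos}
\omega_D\big(G'(x')-G'(x)\big)=|G'(x')-G'(x)|^2.
\end{equation}
This quantity vanishes only for $x'=x$. For $s'=(e',x)\neq s$, the term with $\hat\omega$ is positive by \eqref{e:Y}. Applying ($*$) on $X_0\setminus O$ we obtain (iii).

\subsection{Proof of Proposition \ref{p:model}: Removing balanced measures}
To obtain (iv) we append to $Y$ finitely many functions, provided by the next lemma.

\begin{lemma}\label{l:hull}
Let $|z|=1$ and let $\nu$ be a probability measure on $E$. If
\begin{equation}\label{e:bal}
\int\det\cG_z\Psi\,d\nu=\det\int\cG_z\Psi\,d\nu
\end{equation}
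for every $\Psi\in C^\infty(E;\R^2)$, then $\nu$ is a Dirac mass.
\end{lemma}

\begin{proof}
The fields $H=-x_1H_1-x_2H_2$ and $U=-x_2H_1+x_1H_2+V$ are pointwise independent, and $[H,U]=U$ by \eqref{e:comm}. For a scalar function $f$, the components of $\cG_zf$ in the positive orthonormal basis $(iz,-z)$ are $(Uf,Hf+f)$. Define
\[
\mathbf m(f)=(a(f),b(f))=\Big(\int Uf\,d\nu,\ \int(H+1)f\,d\nu\Big).
\]
The commutation relation gives
\[
Uf\,(H+1)h-Uh\,(H+1)f=U\big(f\,(H+1)h\big)-(H+1)(f\,Uh).
\]
So \eqref{e:bal} for $\Psi=(f,h)$ reads
\begin{equation}\label{e:ab}
a\big(f\,(H+1)h\big)-b(f\,Uh)=a(f)b(h)-a(h)b(f).
\end{equation}
Since $U$ has no zeros, the constant $1$ is a finite sum of functions $f\,Uh$. If $a$ vanished identically, \eqref{e:ab} would give $b(1)=0$, whereas $\mathbf m(1)=(0,1)$. Hence $a\not\equiv0$, and the range of $\mathbf m$ is $\R^2$.

By \eqref{e:ab}, $\mathbf m(f)$ and $\mathbf m(h)$ are parallel whenever $f$ and $h$ have disjoint supports. Suppose that the support of the distribution $\mathbf m$ contains two points. Then there are $f_1,f_2$ with disjoint supports and $\mathbf m(f_i)\neq0$, and these two vectors are parallel. Every function with sufficiently small support has support disjoint from that of $f_1$ or of $f_2$. By a partition of unity the range of $\mathbf m$ is a line, which is a contradiction. So $\mathbf m$ is supported at a single point $e_0$.

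Let $\phi^U_t$ and $\phi^H_t$ be the flows of $U$ and $H$. We differentiate $\int f\circ\phi_{-t}\,d\nu$ in $t$ and use that $a=b=0$ away from $e_0$. This gives
\[
\nu(\phi^U_t(B))=\nu(B),\qquad\nu(\phi^H_t(B))=e^t\nu(B)
\]
for every Borel set $B$ whose trajectories under the respective flow avoid $e_0$ up to time $t$. The complement of the $H$-orbit of $e_0$ is invariant under $\phi^H_t$, so it has measure zero. Let $B$ be a short closed arc of this orbit which does not contain $e_0$. For small $t$ the arcs $\phi^U_t(B)$ are pairwise disjoint and have the same measure, so $\nu(B)=0$. Therefore $\nu=\delta_{e_0}$.
\end{proof}

Start with any $Y$ as in Lemma \ref{l:Y} and the corresponding $G$. Let $\mathcal B$ be the set of probability measures $\nu$ on $X_0$, other than Dirac masses, for which $G_\sharp\nu$ is balanced. By (i)--(iii), Lemma \ref{l:gap} applies to $G(X_0)$, so $\mathcal B$ is weakly$^*$ compact.

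By \eqref{e:pos}, every $\nu\in\mathcal B$ is concentrated on one fibre $E\times\{x\}$, and $x$ depends continuously on $\nu$. We have $x\in\partial\Omega$, since $X_0$ has only one point over each point of $\Omega$. By Lemma \ref{l:hull}, \eqref{e:bal} fails for some $\Psi$. The same $\Psi$ works for all nearby elements of $\mathcal B$. So finitely many maps $\Psi$ suffice for the whole of $\mathcal B$.

Append these maps to $Y$ and repeat Steps 1--3. If the image of a measure $\nu$ under the new map $G$ is balanced, then so is its image under the old one. If $\nu$ were not a Dirac mass, it would thus belong to $\mathcal B$. As $D\iota$ is constant on its support, it would satisfy \eqref{e:bal} for all the appended maps. This is impossible, and (iv) is proved.\qed

\section{Proof of Theorem \ref{t:main}: The linearized problem}

In this section we enlarge the target space and identify $u_0$ and $G$ with $(u_0,0)$ and $(G,0)$. Properties (i) and (iv) of Proposition \ref{p:model} are not affected.

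\begin{proposition}\label{p:lin}
There are $N>N_0$ and symbols $\sigma_s$ on $\R^N$, smooth in $s$ near $X_0$, which satisfy \textup{(ii)} and \textup{(iii)} of Proposition \ref{p:model}, and such that the operator
\[
L:\cC^1_{-1}\to\cC^0_0,\qquad Lw=\sigma_{s(x)}\big(Dw\,(D\iota)^{-1}\big),
\]
has a bounded right inverse and an infinite-dimensional kernel.
\end{proposition}

\subsection{Proof of Proposition \ref{p:lin}: Two linear estimates}
Let $L_0w=\sigma^0_{s(x)}(Dw\,(D\iota)^{-1})$. Ellipticity alone lets us invert $L_0$ up to an error which is more regular than the datum.

\begin{lemma}\label{l:par}
There are bounded linear operators $P:\cC^0_0\to\cC^1_{-1}$ and $R:\cC^0_0\to\cC^1_0$ such that $L_0P=\Id-R$.
\end{lemma}

\begin{proof}
Let $\bar x\in\Omega$ and use the coordinates $x=\bar x+r\rho(\bar x)t$, $t\in B_2$. The coefficients of $r\rho(\bar x)L_0$ differ by $O(r)$ in $C^{0,1/2}(\overline B_2)$ from those of an elliptic operator with constant coefficients. The latter belongs to a compact family of elliptic operators, indexed by $X_0$. Extending the datum and convolving with the fundamental solution, we obtain right inverses $C^{0,1/2}(\overline B_2)\to C^{1,1/2}(\overline B_2)$ for this family, with uniform bounds. For a fixed small $r$, a Neumann series gives the same for $r\rho(\bar x)L_0$, uniformly in $\bar x$.

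Cover $\Omega$ by balls of centre $\bar x_i$ and radius $r\rho(\bar x_i)$ whose doubles have bounded overlap. Let $P_i$ be the right inverses of $L_0$ on the doubles. Let $\chi_i$ be a partition of unity subordinate to the doubles and bounded in $\cC^2_0$. Then $Pf=\sum_i\chi_iP_if$ and $Rf=-\sum_i[L_0,\chi_i]P_if$ have the stated properties, since $[L_0,\chi_i]$ is multiplication by a matrix bounded in $\cC^1_1$.
\end{proof}

Next we invert, on functions of polynomial growth, the operators
\[
\cD_\eps=\gamma_1\partial_1+\gamma_2\partial_2+\eps\sum_{j=3}^m\gamma_j\partial_j,\qquad0\leq\eps\leq1.
\]

\begin{lemma}\label{l:dirac}
There are linear operators $\cT_\eps$ with $\cD_\eps\cT_\eps f=f$ and
\begin{equation}\label{e:T}
\|\cT_\eps f\|_{j-1,k-1}\leq C\|f\|_{j,k}\qquad\text{for }1\leq j\leq4,\ 2\leq k\leq4,
\end{equation}
where $C$ does not depend on $\eps\in[0,1]$. For each $\eps>0$, $\cT_\eps$ is also a bounded right inverse from $\cC^0_4$ to $\cC^1_3$.
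\end{lemma}

\begin{proof}
We first treat $\cD_1$ on $\D\times\R^{m-2}$, without periodicity. Its fundamental solution is $\Gamma(x)=c_m|x|^{-m}\sum_ix_i\gamma_i$. For $x=(z,y)$ and $x'=(z',y')$ with $z'\neq0$, put $t=1-|z|$, $t'=1-|z'|$ and $x^*=((1+t')z'/|z'|,\,y')$. Then $|x'-x^*|=2t'$ and $|x-x^*|\geq t'$.

Let $\Gamma^*(x,x')$ be $\Gamma(x-x')$ minus the Taylor polynomial of degree $7$ of $\Gamma(x-\cdot)$ at $x^*$, evaluated at $x'$. As a function of $x$, the subtracted term lies in the kernel of $\cD_1$. We have
\[
|\Gamma^*(x,x')|\leq C|x-x'|^{1-m}\Big(\frac{t'}{t'+|x-x'|}\Big)^8.
\]
This follows by estimating each term if $|x-x'|\leq8t'$, and from Taylor's formula otherwise. Set $\cT f(x)=\int\Gamma^*(x,x')f(x')\,dx'$. Suppose that $|f|\leq\rho^{-k}$ with $2\leq k\leq8$. Since $t+|x-x'|\leq2(t'+|x-x'|)$, we get
\[
|\cT f(x)|\leq C\int_{\R^m}|x-x'|^{1-m}(t+|x-x'|)^{-k}\,dx'\leq Ct^{1-k}.
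\]
Moreover $\cD_1\cT f=f$. By the interior estimates, $\|\cT f\|_{j+1,k-1}\leq C_j\|f\|_{j,k}$ for $j\geq0$ and $2\leq k\leq8$.

For $\eps>0$ put $f_\eps(z,y)=f(z,\eps y)$ and $\cT_\eps f(z,y)=(\cT f_\eps)(z,y/\eps)$. Let $\cT_0$ be the operator $\cT$ of the case $m=2$, applied for each fixed $y$. These operators commute with translations in $y$. So they preserve periodicity and, by dominated convergence, they commute with $\partial_y$. The last assertion of the lemma is now clear.

Since $\|f_\eps\|_{j,k}\leq\|f\|_{j,k}$, the bounds on the $z$-derivatives of $\cT_\eps f$ are uniform in $\eps$. Applying them to $\partial_y^bf$ we obtain
\[
|\partial_z^a\partial_y^b\cT_\eps f|=|\partial_z^a\cT_\eps\partial_y^bf|\leq C\rho^{1-k-|a|-|b|}\|f\|_{j,k}\qquad\text{for }|a|+|b|\leq j,
\]
where $\partial_z^a$ denotes derivatives in $x_1,x_2$, and $k+|b|\leq8$. This implies \eqref{e:T}.
\end{proof}

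\subsection{Proof of Proposition \ref{p:lin}: The controls}
The matrices $I=\gamma_1\gamma_2$ and $J=\gamma_1\gamma_{m+1}$ are anticommuting orthogonal complex structures on $\R^d$. We let complex numbers act through $I$, so that $\cD_0=2\gamma_1\bar\partial$. The canonical system of $\Sigma$ has no base points, so there are holomorphic $1$-forms $a_1,a_2$ on $\Sigma$ without common zeros. They are linearly independent, because each of them has zeros. For a holomorphic $1$-form $a$ we write $\pi^*a=a(z)\,dz$. Then $\rho\,a(z)$ is the value of $a$ on the vector $e(z)$. Define the real $d\times d$ matrix
\[
M(z)=a_1(z)^4+a_2(z)^4J.
\]
We have $M^TM=(|a_1|^8+|a_2|^8)\Id$. Hence $\rho^4M=\hat M\circ e$ for a smooth invertible matrix function $\hat M$ on $E$. In particular $M\in\cC^j_4$ and $M^{-1}\in\cC^j_{-4}$ for every $j$.

The columns of $M$ are holomorphic and independent of $y$, so $\cD_\eps M=0$. Therefore
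\begin{equation}\label{e:Leps}
\mathcal L_\eps v:=\rho^4\cD_\eps(Mv)=\gamma\big(\hat M(e(z))\,Dv\,\Lambda_\eps\big),\qquad\Lambda_\eps=\mathrm{diag}(1,1,\eps,\dots,\eps).
\end{equation}
For $\eps>0$, the operator $\mathcal L_\eps:\cC^1_{-1}\to\cC^0_0$ has the bounded right inverse $f\mapsto M^{-1}\cT_\eps(\rho^{-4}f)$. Its kernel contains $M^{-1}f$ for every holomorphic polynomial $f:\mathbb C\to\R^d$. The next lemma shows that this kernel is large enough to cancel the error in Lemma \ref{l:par}.

\begin{lemma}\label{l:control}
For every $\vartheta>0$ there are $\eps>0$, functions $\chi_1,\dots,\chi_l\in C^\infty(\Sigma)$, and bounded linear operators $Q_i:\cC^1_0\to\ker\mathcal L_\eps\subset\cC^1_{-1}$ such that
\[
\Big\|\sum_{i=1}^l(\chi_i\circ\pi)\,\partial_1Q_ih-h\Big\|_{0,0}\leq\vartheta\|h\|_{1,0}.
\]
\end{lemma}

\begin{proof}
It suffices to prove the statement with $\cC^5_0$ in place of $\cC^1_0$, since we can then compose with $S_\delta$ and use \eqref{e:moll}. Let $\|h\|_{5,0}\leq1$. All the constructions below are linear in $h$.

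Fix $p\in\Sigma$ and a unit vector $e$ at $p$. The holomorphic form $b=a_2(e)a_1-a_1(e)a_2$ vanishes at $p$, but not identically. Choose a cutoff $\chi$, supported in a small disc around $p$ and equal to $1$ near $p$, such that $b\neq0$ on the support of $d\chi$. The same $\chi$ works for all nearby $(p,e)$. By compactness of $E$, we may thus assume that the constants $C$ below are independent of $p$. They are also independent of $\eps$.

On the lift of the disc which contains $z_0\in\pi^{-1}(p)$ set
\[
f_0(z,y)=\chi(\pi(z))\,(z-z_0)\,M(z_0)\,h(z_0,y),
\]
and let $f_0=0$ outside these lifts. Then $\|f_0\|_{5,3}\leq C$. On the support of $\bar\partial f_0$ we have $|b(z)|\geq c/\rho$, so $\|b^{-2}\bar\partial f_0\|_{4,2}\leq C$. By \eqref{e:T}, the function
\[
f_1=f_0-b^2\,\cT_0\big(2\gamma_1b^{-2}\bar\partial f_0\big)
\]
satisfies $\bar\partial f_1=0$ and $\|f_1\|_{3,3}\leq C$. It agrees with $f_0$ to first order on $\pi^{-1}(p)\times\T^{m-2}$. Hence $v_p=M^{-1}f_1$ satisfies
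\begin{equation}\label{e:vp}
\|v_p\|_{3,-1}\leq C,\qquad\partial_1v_p=h\quad\text{on }\pi^{-1}(p)\times\T^{m-2}.
\end{equation}
Since $\cD_0f_1=0$, we have $\|\cD_\eps f_1\|_{2,4}\leq C\eps$. Define $Q_ph=v_p-M^{-1}\cT_\eps\cD_\eps f_1$. Using \eqref{e:T} again, we get
\begin{equation}\label{e:Qp}
\mathcal L_\eps Q_ph=0,\qquad\|Q_ph-v_p\|_{1,-1}\leq C\eps.
\end{equation}

Now take a partition of unity $\chi_1,\dots,\chi_l$ on $\Sigma$, with $\chi_i$ supported in a ball of radius $\delta$ around a point $p_i$, and with $\sum_i|d\chi_i|\leq C/\delta$. By \eqref{e:vp}, on the support of $\chi_i\circ\pi$ we have $|\partial_1v_{p_i}-h|\leq C\delta$. So the function $\sum_i(\chi_i\circ\pi)(\partial_1v_{p_i}-h)$ is bounded by $C\delta$, and its gradient is bounded by $C/\rho$. With $Q_i=Q_{p_i}$, \eqref{e:interp} and \eqref{e:Qp} show that the norm in the statement is at most $C\delta^{1/2}+C(\delta)\eps$. We choose first $\delta$ and then $\eps$.
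\end{proof}

\subsection{Proof of Proposition \ref{p:lin}: Coupling the systems}
Since $d$ divides $N_0$, we can let $\mathcal L_\eps$ and $Q_i$ act blockwise on $\R^{N_0}$-valued functions. We apply Lemma \ref{l:control} so that the resulting constant satisfies $\vartheta\|R\|\leq\frac12$. Let $N=(l+2)N_0$. For $\R^{N_0}$-valued functions $v_0,\dots,v_{l+1}$ define
\[
L(v_0,\dots,v_{l+1})=\Big(L_0v_0+\sum_{i=1}^l(\chi_i\circ\pi)\,\partial_1v_i,\ \mathcal L_\eps v_1,\dots,\mathcal L_\eps v_{l+1}\Big).
\]
By \eqref{e:Leps}, this operator comes from a smooth family of symbols $\sigma_s$ with $\sigma_s(\xi,0)=(\sigma^0_s\xi,0)$. So (ii) holds. If $\omega$ is the null form given by (iii) for $\sigma^0_s$ at $s=(e,x)$, then by ($*$) the null form
\[
\omega(\xi^0)+\lambda\sum_{i=1}^{l+1}\omega_D\big(\hat M(e)\,\xi^i\,D\iota(x)\Lambda_\eps\big)
\]
tames $\sigma_s$ for large $\lambda$. It agrees with $\omega$ at $G(s')-G(s)$, so (iii) holds too.

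For $f\in\cC^0_0$, Lemmas \ref{l:par} and \ref{l:control} give
\[
L(Pf,Q_1Rf,\dots,Q_lRf,0)=(f+R'f,0,\dots,0),\qquad\|R'f\|_{0,0}\leq\tfrac12\|f\|_{0,0}.
\]
Inverting $\Id+R'$, we solve $Lw=(f,0,\dots,0)$ by a bounded linear operator. For a general right-hand side we first solve the last $l+1$ equations with the right inverse of $\mathcal L_\eps$, and then correct the first one in this way. Finally, $\ker L$ contains $(0,\dots,0,v)$ for every $v\in\ker\mathcal L_\eps$.\qed

\section{Proof of Theorem \ref{t:main}: Conclusion}

Let $Z=G(X_0)\subset\R^{N\times m}$. By (i), there is a smooth map $\mathbf r$ from a neighbourhood of $Z$ to $X$, such that $\mathbf r\circ G$ is the identity near $X_0$. With the symbols of Proposition \ref{p:lin}, set
\[
\Theta(\xi)=\sigma_{\mathbf r(\xi)}\big(\xi-G(\mathbf r(\xi))\big)\in\R^N.
\]
Then $\Theta=0$ on $Z$, and by (ii) we have $d\Theta_{G(s)}=\sigma_s$ for $s\in X_0$. We restrict $\Theta$ to a neighbourhood of $Z$ on which $d\Theta$ is an elliptic symbol. Then $K=\Theta^{-1}(0)$ is a submanifold, with $T_{G(s)}K=\ker\sigma_s$ for $s\in X_0$. By (iii) and (iv), Proposition \ref{p:F} applies. Let $F$ be the resulting integrand, and let $Z_1$ be a neighbourhood of $Z$ in $K$ on which $F\circ\tau=1$.

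Let $g_0=(\iota,u_0)|_{\partial\Omega}$. For $g\in C^1(\partial\Omega;\R^{m+N})$ write $\cE(g-g_0)=(g',g'')$, with values in $\R^m\times\R^N$. For $w\in\cC^1_{-1}$ define
\[
\mathcal N(g,w)=\Theta\Big(D(u_0+g''+w)\,\big(D(\iota+g')\big)^{-1}\Big).
\]
Composition with a smooth function is a smooth operation on H\"older spaces. So, by \eqref{e:ext}, $\mathcal N$ is a smooth map from a neighbourhood of $(g_0,0)$ in $C^1\times\cC^1_{-1}$ to $\cC^0_0$. We have $\mathcal N(g_0,0)=0$ and $\partial_w\mathcal N(g_0,0)=L$.

Let $L^+$ be the right inverse of $L$. For $g$ near $g_0$ and $w_0$ in a small ball of $\ker L$, the implicit function theorem gives a small $h=h(g,w_0)\in\cC^0_0$, smooth in $(g,w_0)$, such that
\[
\mathcal N(g,w)=0\qquad\text{for }w=w_0+L^+h.
\]
Since $w_0=w-L^+Lw$, different choices of $w_0$ give different functions $w$.

If $g$ is close enough to $g_0$, then $\iota+g'$ is an orientation preserving $C^1$ embedding of $\overline\Omega$, smooth in $\Omega$. On the domain $\Omega_g=(\iota+g')(\Omega)$, which does not depend on $w_0$, define
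\[
u=(u_0+g''+w)\circ(\iota+g')^{-1}.
\]
This map is Lipschitz, locally of class $C^{1,1/2}$, and it solves the elliptic system $\Theta(Du)=0$. By difference quotients and the Schauder estimates it is smooth in $\Omega_g$. Its gradient is uniformly close to $Z$, so after shrinking the neighbourhoods we have $Du\in Z_1$ everywhere.

Let $T$ be the integral current carried by the graph of $u$. Since $w$ vanishes on $\partial\Omega$, the boundary of $T$ is the oriented submanifold $g(\partial\Omega)$. Let $S$ be any compactly supported integral current with the same boundary. The form $\varphi$ is exact, $F(\vec T)=\varphi(\vec T)$, and $F\geq\varphi$ on simple vectors. Therefore
\[
F(T)=T(\varphi)=S(\varphi)\leq F(S),
\]
and $T$ is $F$-minimizing. The map $w_0\mapsto T$ is injective. It is continuous in the flat norm, because $u$ depends continuously on $w_0$ in the Lipschitz norm. This proves Theorem \ref{t:main}.\qed

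\subsection{Final remarks}
The construction also applies to nonparametric problems. We call $W:\R^{N\times m}\to\R$ \emph{strongly polyconvex} if it is a function of the minors of $\xi$ whose Hessian is bounded below by a positive multiple of the identity.

\begin{theorem}\label{t:poly}
For every $m\geq2$ there are a smooth bounded domain $\Omega'\subset\R^m$, equal to the unit disc if $m=2$, a smooth strongly polyconvex function $W:\R^{N\times m}\to\R$, and a nonempty open set of Dirichlet data in $C^1(\partial\Omega';\R^N)$ with the following property. For each of these data, the functional $\int_{\Omega'}W(Du)$ has an infinite-dimensional family of global minimizers, all of them Lipschitz and smooth in $\Omega'$.
\end{theorem}

\begin{proof}
Take $\Omega'=\iota(\Omega)$ and $W=\Phi\circ\tau$, with $\Phi$ as in \eqref{e:Phi}. We have $\Phi(t\tau(\xi))>1$ for all $t>1$, so $W\geq1$ everywhere, while $W=1$ on $Z_1$. Apply the construction above to the maps $g$ whose first component is $\iota|_{\partial\Omega}$. Then $g'=0$, and all the resulting maps $u$ satisfy $W(Du)=1$ in $\Omega'$.
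\end{proof}

The proofs of generic uniqueness break down for $F$ at their first ingredient, boundary regularity. Along each radius of $\D$ the point $\pi(z)$ runs through a geodesic ray of $\Sigma$. Since $G$ is an embedding, the oscillation of $G\circ s$ near each point of $\partial\Omega$ is bounded below by a fixed positive constant. This persists under small uniform perturbations. Hence, if the neighbourhoods above are small, our minimizers are not of class $C^1$ up to any boundary point, even when $g$ is smooth.

The codimension $N$ comes from compactness arguments and is not explicit, and the integrand is only of class $C^\infty$. Our argument does not decide whether generic uniqueness holds in codimension two, or for real analytic integrands.

\end{document}
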